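\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation*}{Notation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\llangle}{\langle\!\langle}
\newcommand{\rrangle}{\rangle\!\rangle}

\title{Embeddings into Lie algebras with prescribed subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, over a countable field, any countable family of Lie algebras of countable dimension embeds into a simple two-generated Lie algebra whose only proper subalgebras are the lines and the subalgebras of the given algebras. This is the analogue of Obraztsov's embedding theorem for groups, and it fails over every uncountable field. We also prove that any Lie algebra of countable dimension is the quotient of a Lie algebra of cohomological dimension at most $2$ by a Tarski monster. As an application we obtain a Lie algebra of uncountable dimension that satisfies the minimal condition on subalgebras. The proofs use degenerations to characteristic $p$ in place of small cancellation theory.
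\end{abstract}

\maketitle

\section{Introduction}
Unless stated otherwise, the ground field $K$ is countable. The word \emph{countable} always includes the finite case.

Every line in a Lie algebra is a subalgebra. An infinite-dimensional Lie algebra with no other nonzero proper subalgebras is called a \emph{Tarski monster}, after the groups constructed by A.~Olshanskii \cite{Ol}. The familiar examples are far from this: free Lie algebras, loop algebras and algebras of vector fields all have many proper subalgebras of infinite dimension. The existence of Tarski monsters is recorded as an open problem in \cite[Section~8]{Z1} and in \cite{Z2}. For background on chain conditions in Lie algebras, see \cite{AS}.

We study the more general question of how far the subalgebras of a Lie algebra can be prescribed. Our main result is the following.

\begin{thm}\label{thm.embedding}
Let $(B_i)$ be a countable family of at least two nonzero Lie algebras of countable dimension. Then the free product of the $B_i$ has an infinite-dimensional simple quotient $L$ such that
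\begin{enumerate}
\item the $B_i$ embed into $L$, and their images intersect pairwise trivially,
\item every proper subalgebra of $L$ has dimension at most $1$ or is contained in one of the $B_i$.
\end{enumerate}
\end{thm}

Thus $L$ is generated by any two linearly independent elements that do not lie in a common $B_i$. If all $B_i$ are one-dimensional, then $L$ is a Tarski monster.

The model for this statement is a theorem of V.~Obraztsov \cite{Ob}. It embeds any countable family of countable groups without involutions into a simple group whose proper subgroups are cyclic or conjugate into one of the given groups.

The closest result for Lie algebras is due to L.~Mendon\c{c}a \cite{Me}, who followed C.~Miller and P.~Schupp \cite{MS}. He embeds a countably generated Lie algebra $H$ into a hopfian and cohopfian quotient of $A\ast B$, where $A$ and $B$ are suitable finite-dimensional nilpotent Lie algebras that do not embed into $H$. His proof determines the subalgebras of one fixed finite dimension. Theorem~\ref{thm.embedding} determines all subalgebras. Applied to the family $\{A,B,H\}$, it gives his conclusion over countable fields with no assumption on dimensions, Frattini subalgebras or nilpotency.

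The hypothesis on the field cannot be removed: Theorem~\ref{thm.embedding} fails over every uncountable field (Proposition~\ref{sharp}). The obstruction needs a factor containing a non-abelian free subalgebra. We do not decide whether Tarski monsters exist over uncountable fields.

A Lie algebra version of the construction of E.~Rips \cite{Ri} is also given in \cite{Me}, with a two-generated kernel. If one does not insist on finite presentability, the kernel can be taken to be generated by \emph{any} two independent elements.

\begin{thm}\label{thm.rips}
For every Lie algebra $Q$ of countable dimension there is an exact sequence
\[0\to N\to L\to Q\to 0\]
in which $N$ is a Tarski monster, and $L$ has cohomological dimension at most $2$ and no subalgebra of dimension $2$. In particular, $Q$ embeds into the algebra of outer derivations of $N$.
\end{thm}

Obraztsov used his theorem to construct an uncountable group with the minimal condition on subgroups. An uncountable group whose proper subgroups are all countable had been found earlier by S.~Shelah \cite{Sh}. We obtain the corresponding Lie algebras.

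\begin{coro}\label{coro.chains}
\begin{enumerate}
\item There is a Lie algebra of dimension $\aleph_1$ that satisfies the minimal condition on subalgebras and whose proper subalgebras all have countable dimension.
\item There is a simple two-generated Lie algebra that contains a copy of every finite-dimensional Lie algebra and has only finite-dimensional proper subalgebras. It satisfies the maximal and the minimal condition on subalgebras.
\end{enumerate}
\end{coro}

As in group theory, we impose relations $w(x,y)=g$ one at a time. The Gr\"obner-Shirshov bases without overlaps used in \cite{Me} do not suffice for this, since $x$ and $y$ may contain long pieces of earlier relators. Instead we maintain a degeneration of the algebra to a semidirect product $\Pi\ltimes F(M)$ in characteristic $p$, where $F(M)$ is free on a $\Pi$-module $M$. An element of $M$ with zero annihilator can be imposed as a relation without unexpected consequences. Such elements are inert, or strongly free, in the sense of \cite{An,HL}. The main task is to find them inside an arbitrary subalgebra, and to do so in a way that can be repeated.

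The key input is the nil algebra of Section~\ref{sec.nil}. The observation that high $p$-th powers are cheap relations comes from \cite{BO,Os,SP}. For groups, the passage from a rank estimate to an isoperimetric inequality appears in \cite{LPV}, and the passage from non-amenability to failure of the Ore condition in \cite{BK}. Isoperimetry of subcoalgebras is studied in \cite{Bar}. We prove directly the linear statements that we need.

\begin{notation*}
We write $F(M)$ for the free Lie algebra on a vector space $M$, and $\gamma_j(J)$ for the lower central series of $J$. The enveloping algebra of $\Pi$ is $U(\Pi)$, with coproduct $\Delta$. The ideal generated by $w$ is $\llangle w\rrangle$. Elements of a left module are \emph{independent} if they freely generate a free submodule; over the ground field we say \emph{linearly independent}.
\end{notation*}

\section{Degenerations}\label{sec.deg}
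We use without comment the Poincar\'e-Birkhoff-Witt (PBW) theorem, the freeness of subalgebras of free Lie algebras, and Lazard elimination; see \cite{Ba,Ja}.

Fix a valuation ring $\mathcal O$ of $K$ whose residue field $k$ has characteristic $p>0$. If $K$ has positive characteristic, take $\mathcal O=K$. Otherwise, extend a $p$-adic valuation of $\mathbb Q$ to $K$. The field $k$ is countable.

Our gradings are by \emph{weights} in $\N^r$, where $r\ge2$. The first coordinate is called the \emph{length} and the second the \emph{degree}. In a graded Lie algebra we require each degree to be finite-dimensional, and $1\le \text{length}\le\text{degree}$ on nonzero homogeneous elements. Subscripts such as $M_{\le n}$ refer to the degree, while \emph{homogeneous} refers to the whole weight. When we write $\Pi\ltimes F(M)$, it is understood that $M$ is a graded $\Pi$-module and that the last coordinate of the weight, the \emph{level}, is $0$ on $\Pi$ and $1$ on $M$.

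A \emph{degeneration} $L\rightsquigarrow G$ of a Lie algebra $L$ over $K$ consists of one step of type (a), one of type (b), and finitely many of type (c).
\begin{enumerate}
\item[(a)] Choose an exhaustive ascending filtration $(L_\nu)$ with $[L_\mu,L_\nu]\subseteq L_{\mu+\nu}$, indexed by the pairs (length, degree) in lexicographic order. Pass to the associated graded algebra, which must be graded in the above sense.
\item[(b)] Choose a graded Lie $\mathcal O$-subalgebra that is a lattice in each homogeneous component, and reduce it to $k$.
\item[(c)] Choose a graded ideal $J$ of the current algebra $G$, and pass to
\[G/J\oplus\bigoplus_{j\ge1}\gamma_j(J)/\gamma_{j+1}(J),\]
with $j$ as a new coordinate of the weight.
\end{enumerate}

The length of $0\ne x\in L$ is the first coordinate of the least $\nu$ with $x\in L_\nu$. We call $x$ a \emph{lift} of a nonzero homogeneous $\xi\in G$ if its successive leading forms end with $\xi$. In step (b) this means that the form lies in the lattice and has nonzero reduction. Subtracting an element of smaller length from a lift of $\xi$ gives another lift of $\xi$.

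Following a subspace $H\subseteq L$ through the steps gives a graded subspace $\widehat H\subseteq G$ of the same dimension. The facts below are checked one step at a time. They use only that the index set in (a) is well-ordered and that the components in (b) and (c) are finite-dimensional.
\begin{enumerate}
\item[(D1)] Every nonzero homogeneous element of $\widehat H$ has a lift in $H$. If $H$ is a subalgebra or an ideal, so is $\widehat H$.
\item[(D2)] If $x,y$ lift $\xi,\eta$ and $[\xi,\eta]\ne0$, then $[x,y]$ lifts $[\xi,\eta]$.
\item[(D3)] Lifts of a homogeneous basis of $G$ form a basis of $L$. If $H$ is spanned by some of them, then $\widehat H$ is spanned by the corresponding elements of $G$.
\item[(D4)] For an ideal $I$ of $L$, the induced filtrations and lattice give a degeneration $L/I\rightsquigarrow G/\widehat I$. If $H\supseteq I$, it takes $H/I$ to $\widehat H/\widehat I$.
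\end{enumerate}

\begin{lemma}\label{inert}
Let $L\rightsquigarrow G=\Pi\ltimes F(M)$, and let $\omega\in M$ be homogeneous with zero annihilator in $U(\Pi)$. Let $w$ be a lift of $\omega$ and $I=\llangle w\rrangle$. Then $\widehat I=\llangle\omega\rrangle$, so that
\[L/I\rightsquigarrow \Pi\ltimes F(M/U(\Pi)\omega).\]
The ideal $I$ has no nonzero element shorter than $w$. It is a free Lie algebra, and $I/[I,I]$ is a free $U(L/I)$-module on the class of $w$.
\end{lemma}
\begin{proof}
Write $M=U(\Pi)\omega\oplus C$ as a graded vector space. By Lazard elimination, $\llangle\omega\rrangle$ is freely generated by the subspace $U(F(C))U(\Pi)\omega\cong U(F(C))\otimes U(\Pi)$. Let $(\epsilon_i)$ be an ordered homogeneous basis of $F(C)$, followed by one of $\Pi$. Then the elements $\epsilon^\alpha\cdot\omega$, where $\epsilon^\alpha$ runs over the ordered monomials, freely generate $\llangle\omega\rrangle$. The Hall monomials in these elements, together with the $\epsilon_i$, form a basis of $G$.

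Lift each $\epsilon_i$ to $e_i\in L$. By (D2) and (D3), the Hall monomials in the elements $e^\alpha\cdot w$, together with the $e_i$, form a basis of $L$. So the $e^\alpha\cdot w$ freely generate a subalgebra $I_0\subseteq I$, and $\widehat{I_0}=\llangle\omega\rrangle$. By PBW we have $U(L)=\sum_\alpha U(I_0)e^\alpha$. Hence $I=U(L)\cdot w\subseteq I_0$, and all the assertions follow.
\end{proof}

\begin{example}\label{ex.start}
Let $P$ be the free product of the algebras $B_i$ of Theorem~\ref{thm.embedding}. Enumerate the union of bases of the $B_i$ as $e_1,e_2,\dots$, and give $e_j$ length $1$ and degree $j$. Filter $P$ by the spans of the Lie monomials of weight at most $\nu$.

The multiplication tables of the $B_i$ form a Gr\"obner-Shirshov basis of $P$; see \cite{BoKu} or \cite[Section~2]{Me}. Each of these relations replaces a bracket by terms of smaller length. So step (a) gives the free product of abelian algebras $\bar B_i$ with the same bases. The irreducible regular words span a lattice in it, and step (b) gives the same free product $G$ over $k$.

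Let $J$ be the kernel of $G\to\Pi=\bigoplus_i\bar B_i$. The augmentation ideal of $U(G)$ is $\bigoplus_iU(G)\otimes_{U(\bar B_i)}U(\bar B_i)_+$, and both $U(G)$ and $U(\Pi)$ are free over $U(\bar B_i)$. Since $H_*(J,k)=\operatorname{Tor}_*^{U(G)}(U(\Pi),k)$, we get $H_2(J,k)=0$ and
\[M:=J/[J,J]\subseteq\bigoplus_iU(\Pi)\otimes_{U(\bar B_i)}U(\bar B_i)_+\subseteq\bigoplus_iU(\Pi).\]
A positively graded Lie algebra with $H_2=0$ is free. So step (c) gives a degeneration $P\rightsquigarrow\Pi\ltimes F(M)$, in which $\Pi$ is concentrated in length $1$ and $M$ embeds into a free module.
\end{example}

\section{Almost free modules}\label{sec.modules}
In this section and the next we work over $k$. Let $\Pi$ be a graded Lie algebra and $U=U(\Pi)$. If $g$ runs over a homogeneous basis of $\Pi$, the primitive elements $g^{p^j}$ form a basis of a restricted Lie algebra $\widetilde\Pi$, whose restricted enveloping algebra is $U$. Order this basis by decreasing degree. The ordered products with exponents less than $p$ form a basis of $U$, and we call them \emph{monomials}. A monomial $\gamma$ \emph{divides} $\beta$ if each exponent in $\gamma$ is at most the corresponding exponent in $\beta$.

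Let $U^{[e]}$ be the subalgebra generated by $\widetilde\Pi_{>e}$. It is stable under commutators with $\Pi$, so $U_{\le n}U^{[e]}\subseteq U^{[e]}U_{\le n}$. The finitely many monomials whose factors have degree at most $e$ form a basis of $U$ as a left $U^{[e]}$-module.

Define operators $D_\gamma$ by $\Delta(u)=\sum_\gamma D_\gamma(u)\otimes\gamma$, where $\gamma$ runs over the monomials. If $\gamma$ divides $\beta$, then $D_\gamma(\beta)$ is a nonzero multiple of the monomial obtained by deleting $\gamma$ from $\beta$. Otherwise it is zero. Hence $D_\gamma(u)=0$ if and only if $\gamma$ divides no monomial of $u$.

We call a $\Pi$-module $M$ \emph{almost free} if for each finite-dimensional subspace $X\subseteq M$ there is $e$ such that $U^{[e]}\otimes X\to M$ is injective. Free modules are almost free, and so are submodules of almost free modules.

\begin{lemma}\label{basic}
Let $M$ be a graded almost free module.
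\begin{enumerate}
\item Every nonzero $c\in\widetilde\Pi$ lying in a single degree acts injectively on $M$.
\item For $0\ne x\in M$ there is $\kappa$ with the following property: if $0\neq u\in U$, then $D_\gamma(u)x\ne0$ for some monomial $\gamma$ of degree at most $\kappa$.
\item If $x_1,\dots,x_l\in M$ are nonzero and homogeneous, then no nonzero element of $U_{\le l}$ kills $x_1\otimes\cdots\otimes x_l$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Given $e$, the nonzero element $c^{p^j}$ lies in $U^{[e]}$ for large $j$.

(2) Choose $e$ such that $U^{[e]}$ acts freely on $x$. Write $u=\sum b_\beta\beta$ with $b_\beta\in U^{[e]}$, where the factors of each $\beta$ have degree at most $e$. If $\gamma$ has maximal degree subject to $b_\gamma\ne0$, then $D_\gamma(u)=b_\gamma$. So we can take for $\kappa$ the largest degree of any such $\beta$.

(3) We use induction on $l$, the case $l=0$ being trivial. Put $\xi=x_1\otimes\cdots\otimes x_{l-1}$, and suppose that a nonzero $u$ of degree at most $l$ kills $\xi\otimes x_l$. We may assume that $u$ lies in a single degree, which must be positive. Then $\sum_\gamma D_\gamma(u)\xi\otimes\gamma x_l=0$. Let $j$ be the least positive degree of a monomial $\gamma$ with $D_\gamma(u)\ne0$. The monomials of degree $j$ with this property have just one factor, so by (1) the corresponding elements $\gamma x_l$ are linearly independent. Hence $D_\gamma(u)\xi=0$ for each of them, contrary to the induction hypothesis.
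\end{proof}

\begin{lemma}\label{induced}
Let $A=U(\Pi\ltimes\Pi_1)$ and $U_1=U(\Pi_1)$, where $\Pi_1$ is graded. If $M$ is a graded almost free $\Pi$-module, then $A\otimes_UM=U_1\otimes M$ is an almost free $A$-module.
\end{lemma}
\begin{proof}
Given $n$, choose $e\ge n$ such that $U^{[e]}\otimes M_{\le n}\to M$ is injective. We have $A^{[e]}=U_1^{[e]}\otimes U^{[e]}$. For homogeneous $u\in U$ and $x\in M$, and for $\sigma,f\in U_1$,
\[\sigma u\cdot(f\otimes x)=\sigma f\otimes ux+(\text{terms of smaller degree in }M).\]
The map $U_1^{[e]}\otimes (U_1)_{\le n}\to U_1$ is injective as well. Looking at the terms with $\deg u+\deg x$ maximal shows that $A^{[e]}\otimes(U_1)_{\le n}\otimes M_{\le n}\to U_1\otimes M$ is injective.
\end{proof}

The next lemma is what allows the construction to continue after a relation has been added. We regard $M$ as an abelian Lie algebra, with enveloping algebra the symmetric algebra $S$.

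\begin{lemma}\label{killing}
Let $M$ be graded and almost free, and let $y_1,\dots,y_4\in M$ be homogeneous and independent. Put $A=U(\Pi\ltimes M)=S\otimes U$ and
\[\omega=y_1\otimes y_2-y_2\otimes y_1+y_3\otimes y_4-y_4\otimes y_3\in S\otimes M.\]
Then $\omega$ has zero annihilator in $A$, and $(S\otimes M)/A\omega$ is almost free.
\end{lemma}
\begin{proof}
The elements $1\otimes y_i$ are independent over $A$. The coefficients of $v\omega$ with respect to them are, up to sign and order, the products $vy_i\in A$. Since $A$ is a domain, the first assertion follows.

Fix $n\ge\max_i\deg y_i$ and put $X=(S\otimes M)_{\le 6n}$. By Lemma~\ref{induced} there is $e\ge4n$ such that $A^{[e]}\otimes X\to S\otimes M$ is injective. Put $m=e+n$. We claim that
\begin{equation}\label{gap}
v\omega\in A^{[m]}(S\otimes M)_{\le n}\quad\Longrightarrow\quad v\in A^{[e]}A_{\le4n}.
\end{equation}

Define the monomials of $S$ using a homogeneous basis of $M$ that contains all the elements $\gamma y_i$. We refer to the elements of this basis as variables. On $A=S\otimes U$, let $D_\gamma$ act on the factor $U$, and let $\partial_\alpha$ be the analogous operator on the factor $S$. If $\alpha$ is a variable, then $\partial_\alpha$ is the usual partial derivative.

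An element of $\widetilde\Pi_{>m}$ acts on $S$ as a derivation that takes each variable into $M_{>m}$. So $S^{[m]}S_{\le n}$ is stable under $A^{[m]}$. The hypothesis of \eqref{gap} therefore gives $vy_i\in S^{[m]}S_{\le n}\otimes U$, and so
\[\partial_\alpha(vy_i)=0\qquad\text{whenever }n<\deg\alpha\le m.\]
Note that $vy_i=\sum_\gamma(\gamma y_i)D_\gamma(v)$. If $\alpha$ involves none of the variables $\gamma y_i$ for this $i$, it follows that $\partial_\alpha(vy_i)=\partial_\alpha(v)y_i$. Thus $\partial_\alpha(v)=0$ if $n<\deg\alpha\le m$ and $\alpha$ avoids all the $\gamma y_1$ or all the $\gamma y_2$.

Any monomial $\alpha$ is the product of a monomial in the $\gamma y_1$ and a monomial avoiding them. If $2n<\deg\alpha\le m$, one of these two divisors has degree in $(n,m]$, so $\partial_\alpha(v)=0$. Next let $n<\deg\gamma\le e$, and consider the variable $\eta=\gamma y_1$. Its degree lies in $(n,m]$, so $\partial_\eta(v)=0$ and
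\[0=\partial_\eta(vy_1)=\partial_\eta(v)y_1+D_\gamma(v)=D_\gamma(v).\]

So for each basis element $\alpha\otimes\gamma$ occurring in $v$, neither $\alpha$ nor $\gamma$ has a divisor of degree in $(2n,e]$. As $e\ge4n$, in each of them the factors of degree at most $e$ have total degree at most $2n$. Hence $v\in S^{[e]}S_{\le2n}U^{[e]}U_{\le2n}\subseteq A^{[e]}A_{\le4n}$, which proves \eqref{gap}.

Let $Y$ be a complement of $A\omega\cap(S\otimes M)_{\le n}$ in $(S\otimes M)_{\le n}$. By \eqref{gap}, the intersection $A^{[m]}Y\cap A\omega$ is contained in $A^{[e]}Y\cap A^{[e]}(A\omega\cap X)$. This is zero by the choice of $e$. So $A^{[m]}\otimes Y$ embeds into $(S\otimes M)/A\omega$. Since $n$ can be taken arbitrarily large, the quotient is almost free.
\end{proof}

\section{Independent elements in nil algebras}\label{sec.nil}
We call a graded Lie algebra \emph{nil} if all its homogeneous elements are ad-nilpotent.

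\begin{prop}\label{nil}
Let $V$ be a finite-dimensional graded $\Pi$-module, and let $g_{11},g_{12},g_{21},g_{22},h_1,h_2\in V$ be linearly independent. Then $F(V)$ has a $\Pi$-invariant graded ideal with nil quotient $\Pi_1$ such that
\[s_1=g_{11}h_1+g_{12}h_2\quad\text{and}\quad s_2=g_{21}h_1+g_{22}h_2\]
are independent in the left module $U(\Pi_1)$.
\end{prop}
\begin{proof}
Let $T=U(F(V))$ be the tensor algebra of $V$. For large $e$ the elements of $\widetilde\Pi_{>e}$ kill $V$, and hence $T$. So $U$ acts on $T$ and on $T\otimes V$ through a quotient of some finite dimension $n_0$.

Since $k$ is countable, we can choose a power $q(c)$ of $p$ for each nonzero homogeneous $c\in F(V)$ in such a way that
\[n_0\sum_c 1/q(c)\le 1/6.\]
Let $\Hc$ be the quotient of $T$ by the ideal generated by all $u\cdot c^{q(c)}$ with $u\in U$. These elements are primitive, so $\Hc$ is a graded cocommutative Hopf algebra on which $\Pi$ acts. Let $\Pi_1$ be the image of $F(V)$ in $\Hc$. It is nil, because $(\ad c)^q=\ad(c^q)$ when $q$ is a power of $p$.

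Let $Z$ be the kernel of the multiplication $\mu\colon\Hc\otimes V\to\Hc$. As a left $\Hc$-module, $Z$ is generated by the images of the defining relators under $T_+=T\otimes V\to\Hc\otimes V$.

For a linear form $\varphi$ on $\Hc$ put $D_\varphi=(1\otimes\varphi)\Delta$. These operators form an algebra. For $v\in V$ we have
\begin{equation}\label{leibniz}
D_\varphi(vh)=vD_\varphi(h)+D_{\varphi'}(h),\qquad D_\varphi(hv)=D_\varphi(h)v+D_{\varphi''}(h),
\end{equation}
where $\varphi'(h)=\varphi(vh)$ and $\varphi''(h)=\varphi(hv)$. Call a subspace of $\Hc\otimes V$ \emph{stable} if it is invariant under all $D_\varphi\otimes1$.

\medskip
\textbf{Claim:} If $E$ is finite-dimensional and stable, then $\dim(Z\cap E)\le\frac16\dim E$.

\medskip
\emph{Proof of the Claim:} Factor out of $\Hc$ the elements of $\widetilde{F(V)}_{>m}$, where $m$ exceeds all degrees occurring in $E$. The result is a finite-dimensional Hopf algebra $\bar\Hc$ with an action of $\Pi$, and $E$ embeds into $\bar\Hc\otimes V$ as a stable subspace.

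Let $\bar Z$ be the image of $Z$, and let $\partial c\in\bar\Hc\otimes V$ be the image of $c\in T\otimes V$. Then
\[\bar Z\subseteq\sum_cU\cdot\bigl(\bar\Hc\, c^{q(c)-1}\partial c\bigr),\]
because the right side is an $\bar\Hc$-submodule containing the images of the relators. The $q(c)$-th power of right multiplication by $c$ on $\bar\Hc$ is zero, so $\dim\bar\Hc c^{q(c)-1}\le\dim\bar\Hc/q(c)$. Therefore $\dim\bar Z\le\frac16\dim\bar\Hc$.

For stable $E\subseteq\bar\Hc\otimes V$ put $f(E)=\dim(\bar Z\cap E)-\frac16\dim E$. Suppose that the maximum of $f$ is positive, and take a maximizing $E$ of largest dimension. For $v\in V$, the subspaces $E+vE$ and $E_0=\{x\in E: vx\in E\}$ are stable by \eqref{leibniz}. As $\bar Z$ is a submodule, we have
\begin{align*}
\dim(E+vE)+\dim E_0&=2\dim E,\\
\dim(\bar Z\cap(E+vE))+\dim(\bar Z\cap E_0)&\ge2\dim(\bar Z\cap E).
\end{align*}
So $E+vE$ also maximizes $f$, and hence $vE\subseteq E$. Thus $E$ is a submodule.

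Applying a suitable $D_\varphi\otimes 1$ to a nonzero element of $E$, with $\varphi$ supported in its top degree, we find an element $1\otimes v\ne0$ in $E$. So $\dim E\ge\dim\bar\Hc$, and $f(E)\le0$. This contradiction proves the claim.

\medskip
We now show that $s_1,s_2$ are independent in $\Hc$. Suppose that $\sigma_1s_1+\sigma_2s_2=0$ with $(\sigma_1,\sigma_2)\ne0$. Put $\tau_j=\sigma_1g_{1j}+\sigma_2g_{2j}$, so that $\tau_1h_1+\tau_2h_2=0$.

Let $C_\sigma$ be the span of all $D_\varphi(\sigma_i)$, and let $a>0$ be its dimension. By cocommutativity, the kernel of $\varphi\mapsto(D_\varphi(\sigma_1),D_\varphi(\sigma_2))$ is the annihilator of $C_\sigma$. So this map has rank $a$. Define $C_\tau$ and its dimension $b$ in the same way.

Let $E_1$, $E_2$ and $E_3$ be the stable subspaces generated respectively by
\[\sigma_1\otimes g_{11}+\sigma_2\otimes g_{21},\qquad \sigma_1\otimes g_{12}+\sigma_2\otimes g_{22},\qquad\tau_1\otimes h_1+\tau_2\otimes h_2.\]
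Their sum $E$ is direct and has dimension $2a+b$. By \eqref{leibniz},
\[\mu(E)\subseteq C_\sigma+C_\tau\qquad\text{and}\qquad C_\tau\subseteq\mu(E_1+E_2)+C_\sigma.\]
The first inclusion gives $\dim(Z\cap E)\ge a$. The second gives $b\le3a$, so $\dim E\le5a$. This contradicts the claim.

Finally, let $\pi\colon U(\Pi_1)\to\Hc$ be the natural map. The homomorphism $\rho=(1\otimes\pi)\Delta$ from $U(\Pi_1)$ to $U(\Pi_1)\otimes\Hc$ is injective. Also, $\rho(s_i)$ is $1\otimes s_i$ plus terms of positive degree in the first factor. Given a nontrivial relation between $s_1$ and $s_2$ in $U(\Pi_1)$, apply $\rho$ and keep the terms of lowest degree in the first factor. This gives a nontrivial relation in $\Hc$, which is impossible.
\end{proof}

\section{Adding one relation}\label{sec.relation}
Let $L\rightsquigarrow G=\Pi\ltimes F(M)$ be a degeneration. A subalgebra of $L$, or a graded subalgebra of $G$, is \emph{non-elementary} if it has dimension at least $2$ and contains an element of length at least $2$. Clearly $H\subseteq L$ is non-elementary if and only if $\widehat H$ is.

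We call the degeneration \emph{admissible} if $M$ is almost free and
\begin{equation}\label{N}
\widehat H\cap M\ne0\quad\text{for every subalgebra $H\subseteq L$ with $\widehat H\cap\Pi$ non-elementary.}
\end{equation}
The degeneration of Example~\ref{ex.start} is admissible, since \eqref{N} is vacuous there. We will often use the following consequence of Lemma~\ref{basic}(1): if both $\widehat H\cap\Pi$ and $\widehat H\cap M$ are nonzero, then $\widehat H\cap M$ is infinite-dimensional.

Let $J$ be a $\Pi$-invariant graded ideal of $F(M)$, and put $\Pi_1=F(M)/J$ and $U_1=U(\Pi_1)$. Since $J$ is free, step (c) along $J$ extends the degeneration to
\[G'=\Pi'\ltimes F(M'),\qquad\Pi'=\Pi\ltimes\Pi_1,\qquad M'=J/[J,J].\]
We write $\widehat H'$ for the resulting degeneration of $H$. Its part of level $0$ is the image of $\widehat H$ in $\Pi'$, and its part of level $1$ is the image of $\widehat H\cap J$ in $M'$.

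Let $d\colon F(M)\to U_1\otimes M$ be the $\Pi$-equivariant map defined by $dx=1\otimes x$ for $x\in M$ and by $d[x,y]=x\,dy-y\,dx$. Followed by the multiplication $\mu\colon U_1\otimes M\to U_1$, it gives the projection to $\Pi_1$. It induces an embedding of $\Pi'$-modules $M'\to U_1\otimes M$ (the Magnus-Shmel'kin embedding, see \cite{Ba}). We identify $M'$ with its image.

\begin{lemma}\label{layer}
If $L\rightsquigarrow G$ is admissible and $\Pi_1$ is nil, then $L\rightsquigarrow G'$ is admissible.
\end{lemma}
\begin{proof}
By Lemma~\ref{induced}, both $U_1\otimes M$ and $M'$ are almost free. Let $H$ be a subalgebra of $L$. Put $C=\widehat H\cap F(M)$, and let $\bar C$ be its image in $\Pi_1$. Assume that $\widehat H'\cap\Pi'=(\widehat H\cap\Pi)\oplus\bar C$ is non-elementary. We must find $z\in C\cap J$ with $dz\ne0$.

Suppose first that $\dim\bar C\ge2$. As $\bar C$ is graded and nil, it contains two linearly independent commuting homogeneous elements $\bar x,\bar y$. Indeed, take any linearly independent homogeneous pair, and replace $\bar y$ by the last nonzero $(\ad\bar x)^j\bar y$. Let $x,y\in C$ be preimages, so that $[x,y]\in C\cap J$.

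If $d[x,y]=0$, then $\bar x\,dy=\bar y\,dx$. Since $U_1\otimes M$ is free over the polynomial ring $k[\bar x,\bar y]$, we get $dx=\bar x m$ for some $m$. Applying $\mu$ gives $\bar x=\bar x\mu(m)$. This is impossible, as $\mu(m)$ lies in the augmentation ideal of the domain $U_1$. So $z=[x,y]$ works.

Now suppose that $\dim\bar C\le1$. Then there is a nonzero homogeneous $c\in\widehat H\cap\Pi$. There is also a homogeneous $x\in C$ with $dx\ne0$: if $\bar C\ne0$ take $x\notin J$, and if $\bar C=0$ use \eqref{N} to take $0\neq x\in\widehat H\cap M$. By Lemma~\ref{basic}(1), we have $d(c^j\cdot x)=c^j\cdot dx\ne0$ for all $j$. The elements $c^j\cdot x\in C$ have distinct degrees, so all but at most one of them lie in $J$.
\end{proof}

\begin{lemma}\label{wronskian}
Let $L\rightsquigarrow G$ be admissible, and let $H$ be a subalgebra with $\widehat H\cap\Pi$ non-elementary. Form $G'$ using $J=\gamma_2(F(M))$. Then for every $n$ there are linearly independent homogeneous elements $z_1,\dots,z_m\in\widehat H'\cap M'$, with $m\ge6$, such that
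\begin{enumerate}
\item they all have the same weight, and length greater than $n$,
\item no nonzero element of $U(\Pi')$ kills all of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Here $U_1$ is the symmetric algebra $S$ of $M$. Write $U=U(\Pi)$. The space $\widehat H\cap M$ is infinite-dimensional. Choose nonzero homogeneous $x,x'$ in it with $\deg x<\deg x'$, and put
\[z=d[x,x']=x\otimes x'-x'\otimes x.\]
If $f\in S$ is a product of homogeneous elements of $\widehat H\cap M$, then $fz\in\widehat H'\cap M'$.

Take $\kappa$ for $x'$ as in Lemma~\ref{basic}(2), so large that there are $m\ge6$ monomials $\gamma_1,\dots,\gamma_m$ of degree at most $\kappa$ in $U$. Choose nonzero homogeneous $x_1,x_2,\ldots\in\widehat H\cap M$ with $\deg x_{j+1}>\deg x_j+\kappa$. Divide them into disjoint blocks of $\kappa$ elements, and let $f_1,f_2,\ldots\in S$ be the products of the blocks.

The weights of the $x_j$ generate a finitely generated abelian group $\Gamma$. After discarding some blocks, we may assume that the weights of $f_1,\dots,f_m$ are congruent modulo $p\Gamma$.

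The subspaces $U_{\le\kappa}x_j$ lie in disjoint ranges of degrees, so the multiplication of $S$ is injective on their tensor products. By Lemma~\ref{basic}(3), for each $j$ the elements $\gamma_1f_j,\dots,\gamma_mf_j$ are linearly independent. Distinct $j$ involve disjoint sets of variables. Consequently
\[\det(\gamma_if_j)\ne0\quad\text{in }S.\]
Derivations kill $p$-th powers, so this remains true if we multiply the $f_j$ by $p$-th powers of products of the $x_l$. By the congruence above, we can do this so that all $f_j$ have the same weight, and length greater than $n$. Put $z_j=f_jz$. These elements are linearly independent and satisfy (1).

Suppose that $0\ne u\in U(\Pi')=S\otimes U$ kills every $z_j$. Write $u=\sum_\beta\sigma_\beta\beta$ with $\sigma_\beta\in S$, and let $t$ be the largest degree of a monomial $\beta$ with $\sigma_\beta\ne0$. With $D_\gamma$ acting on the factor $U$, we have
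\[0=u\cdot f_jz=\sum_\gamma(\gamma f_j)\,D_\gamma(u)z.\]
The terms with $\deg\gamma>\kappa$ lie in $W=S\otimes M_{<t-\kappa+\deg x'}$. The quotient $(S\otimes M)/W$ is free over $S$ and the determinant above is nonzero. Hence $D_{\gamma_i}(u)z\in W$ for all $i$.

The component of $D_{\gamma_i}(u)z$ of degree $t-\deg\gamma_i+\deg x'$ in $M$ must therefore vanish:
\[\sum_{\deg\beta=t}\sigma_\beta x\otimes D_{\gamma_i}(\beta)x'=0\qquad(1\le i\le m).\]
Cancel $x$ and expand the $\sigma_\beta$ in a basis of $S$. This gives a nonzero $u'\in U$ with $D_{\gamma_i}(u')x'=0$ for all $i$, contrary to the choice of $\kappa$.
\end{proof}

\begin{prop}\label{step}
Suppose that $L$ has an admissible degeneration. Let $H\subseteq L$ be a non-elementary subalgebra, let $g\in L$ and let $\ell\in\N$. Then there is $w\in H$ of length greater than $\ell$ such that the ideal $I=\llangle w-g\rrangle$ has the following properties.
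\begin{enumerate}
\item $L/I$ has an admissible degeneration whose first step uses the induced filtration.
\item $I$ has no nonzero element of length at most $\ell$.
\item $I$ is free, and $I/[I,I]$ is a free $U(L/I)$-module on the class of $w-g$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $\ell$ is at least the length of $g$. We extend the degeneration four times, each time with a nil quotient $\Pi_1$. By Lemma~\ref{layer} it stays admissible. After each of the first three extensions we drop the primes.

\subsection*{Step 1} Use $J=\gamma_c(F(M))$, with $c$ so large that the image of $\widehat H$ in $\Pi'$ is non-elementary. So we may assume that $\widehat H\cap\Pi$ is non-elementary.

\subsection*{Step 2} Use $J=\gamma_2(F(M))$. By Lemma~\ref{wronskian}, the space $\widehat H\cap M$ now contains six linearly independent elements $g_{ij},h_j$ of the same weight. Let $\delta$ be their degree. By the same lemma it also contains elements $z_1,\dots,z_m$ of a common weight, with length greater than $\ell$ and $\delta$, whose annihilators in $U(\Pi)$ intersect trivially.

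\subsection*{Step 3} Put $V=M/M_{>\delta}$. In $V$, the $z_j$ vanish and the six elements are killed by $\Pi$. Take $\Pi_1$, $s_1$ and $s_2$ from Proposition~\ref{nil}, and let $J$ be the kernel of $F(M)\to F(V)\to\Pi_1$.

Distinct words of equal length in $s_1,s_2$ are independent in $U_1$, as one sees by removing the last letters and using induction. Choose $4m$ such words $\theta_{tj}$, where $1\le t\le4$ and $1\le j\le m$. Regard them as elements of $U(\widehat H\cap F(M))$, and put
\[y_t=\sum_j\theta_{tj}\cdot z_j\in\widehat H\cap J.\]
Since $z_j\in J$, we have $dy_t=\sum_j\theta_{tj}\otimes z_j$.

The $\theta_{tj}$ are killed by $\Pi$ in $U_1$. So if $a_t=\sum_\beta\sigma_{t\beta}\beta\in U_1\otimes U(\Pi)$, then
\[\sum_ta_t\,dy_t=\sum_{t,j,\beta}\sigma_{t\beta}\theta_{tj}\otimes\beta z_j.\]
If this vanishes, then $\sum_\beta\sigma_{t\beta}\otimes\beta z_j=0$ for all $t$ and $j$. By the choice of the $z_j$, every $a_t$ is then zero.

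After this extension, $\widehat H\cap M$ therefore contains four independent elements $y_1,\dots,y_4$. They have the same weight, and length greater than $\ell$.

\subsection*{Step 4} Use $J=\gamma_2(F(M))$ once more, and put $A=U(\Pi')$. The class of $[y_1,y_2]+[y_3,y_4]$ in $\widehat H'\cap M'$ is the element $\omega$ of Lemma~\ref{killing}. Let $w\in H$ be a lift of $\omega$. Then $w-g$ is a lift too. Lemma~\ref{inert} gives (2), (3) and a degeneration
\[L/I\rightsquigarrow\Pi'\ltimes F(M'/A\omega).\]
The module $M'/A\omega$ is almost free by Lemma~\ref{killing}.

It remains to check \eqref{N}. Let $H_1\supseteq I$ be a subalgebra of $L$ such that
\[\widehat H_1'\cap\Pi'=(\widehat H_1\cap\Pi)\oplus(\widehat H_1\cap M)\]
is non-elementary. By (D4), we must show that $\widehat H_1'\cap M'\not\subseteq A\omega$.

We have $\dim(\widehat H_1\cap M)\ge2$. This is clear if $\widehat H_1\cap\Pi=0$. Otherwise $\widehat H_1\cap M$ is nonzero by \eqref{N}, and hence infinite-dimensional. Take linearly independent homogeneous $x,y\in\widehat H_1\cap M$. Then $x\otimes y-y\otimes x$ lies in $\widehat H_1'\cap M'$, and it is a tensor of rank $2$ in $M\otimes M\subseteq S\otimes M$.

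On the other hand, $A\omega\cap(M\otimes M)=U(\Pi)\omega$. If $u\neq0$, then $u\omega$ has a nonzero component in each of the four blocks
\[U(\Pi)y_i\otimes U(\Pi)y_j,\qquad(i,j)=(1,2),(2,1),(3,4),(4,3),\]
and no other components. So it has rank at least $4$. Hence $x\otimes y-y\otimes x\notin A\omega$.
\end{proof}

\section{Embeddings with prescribed subalgebras}\label{sec.embeddings}
Let $P$ be the free product of the $B_i$, filtered as in Example~\ref{ex.start}. Call a pair of elements in a quotient of $P$ \emph{general} if they are linearly independent and do not lie in the image of a single $B_i$.

\begin{lemma}\label{general}
Let $I$ be an ideal of $P$ with no nonzero element of length at most $2$. Then every general pair in $P/I$ generates a non-elementary subalgebra.
\end{lemma}
\begin{proof}
We may assume that both elements have length $1$. They are then represented by $x=\sum x_i$ and $y=\sum y_i$, with $x_i,y_i\in B_i$. Modulo elements of length $1$, the bracket $[x,y]$ is
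\[\sum_{i<j}(x_i\otimes y_j-y_i\otimes x_j)\in\bigoplus_{i<j}B_i\otimes B_j.\]
Suppose that this vanishes. There are at least two indices $i$ with $(x_i,y_i)\ne0$. For any of them, $x_i$ and $y_i$ must be linearly dependent, and the same dependence holds between $x_j$ and $y_j$ for all $j$. So $x$ and $y$ are linearly dependent, a contradiction. Thus $[x,y]$ has length $2$ in $P$, and hence also in $P/I$.
\end{proof}

Both of our theorems will follow from the next one.

\begin{theorem}\label{main}
Let $N_0$ be an ideal of $P$ that contains a general pair. Then there is an ideal $I\subseteq N_0$ of $P$, with no nonzero element of length at most $2$, such that $N=N_0/I$ is infinite-dimensional and every proper subalgebra of $N$ has dimension at most $1$ or lies in the image of some $B_i$.
\end{theorem}
\begin{proof}
Fix a general pair $x_0,y_0\in N_0$. As $N_0$ is countable, we can enumerate all triples of its elements as $(x_n,y_n,g_n)$, $n\ge1$. We construct successive quotients $L_n$ of $L_0=P$, each with an admissible degeneration, and integers $\ell_1<\ell_2<\cdots$. The kernel of $L_{n-1}\to L_n$ will have no nonzero element of length at most $\ell_n$. We take $\ell_1$ greater than $2$ and than the lengths of $x_0$ and $y_0$, so that this pair stays general.

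Suppose that $L_{n-1}$ has been constructed. The image of $N_0$ in it is non-elementary by Lemma~\ref{general}. By Proposition~\ref{step} it contains elements of arbitrarily large length, so it is infinite-dimensional. Choose an $n$-dimensional subspace $X_n$ of this image, and let $\ell_n>\ell_{n-1}$ exceed the lengths of the elements of $X_n$.

If the pair $x_n,y_n$ is not general in $L_{n-1}$, put $L_n=L_{n-1}$. Otherwise it generates a non-elementary subalgebra $H$. Apply Proposition~\ref{step} to $H$, $g_n$ and $\ell_n$, and put $L_n=L_{n-1}/\llangle w-g_n\rrangle$. In $L_n$, the element $g_n$ belongs to the subalgebra generated by $x_n$ and $y_n$.

Let $I$ be the union of the kernels of the maps $P\to L_n$. All the relators come from $N_0$, so $I\subseteq N_0$. Lengths do not increase under the quotient maps. Hence $I$ has no nonzero element of length at most $2$, and each $X_n$ embeds into $N$. In particular $N$ is infinite-dimensional, and the $B_i$ embed into $P/I$ with trivial pairwise intersections.

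A pair in $N_0$ that is general in $P/I$ is general in every $L_n$. By construction, it generates $N$. Finally, let $H\subseteq N$ be a subalgebra of dimension at least $2$ with no general pair. A nonzero $x\in H$ lies in some $B_i$, and this $i$ is unique. Every element of $H$ linearly independent from $x$ lies in the same $B_i$. So $H\subseteq B_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.embedding}]
Apply Theorem~\ref{main} with $N_0=P$, and put $L=P/I$. Only simplicity remains to be shown.

Let $\mathfrak a$ be a nonzero proper ideal. The space $L$ is not the union of its two proper subspaces $\mathfrak a$ and $\sum B_i$, so we can choose $x$ outside both. The subalgebra $\mathfrak a+Kx$ has dimension at least $2$ and lies in no $B_i$, so it is $L$. Thus $\mathfrak a$ has codimension $1$. Being infinite-dimensional, it lies in some $B_i$. But $B_i$ has codimension at least $2$, since $L$ contains another factor and elements of length $2$. This is a contradiction.
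\end{proof}

\section{A Rips construction with a monster as kernel}\label{sec.rips}
We now prove Theorem~\ref{thm.rips}. Let $P$ be free on a countable set $X$, with an epimorphism $P\to Q$ that kills at least two elements of $X$. Regard $P$ as a free product of one-dimensional algebras. Apply Theorem~\ref{main} to the kernel $N_0$ of this epimorphism, and put $L=P/I$. Then $L/N\cong Q$, and $N$ is a Tarski monster.

If two elements spanned a subalgebra of dimension $2$ in $L$, they would do so in some $L_n$. That subalgebra would be non-elementary by Lemma~\ref{general}, and hence infinite-dimensional by Proposition~\ref{step}. So $L$ has no subalgebra of dimension $2$. It follows that the centralizer of $N$ in $L$ is zero, and so $Q$ embeds into the outer derivations of $N$.

Let $R_n\subseteq P$ be a set of representatives of the relators imposed to form $L_n$, and put $U_n=U(L_n)$. We claim that the complex
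\[0\to U_n^{(R_n)}\to U_n^{(X)}\to U_n\to K\to0,\]
whose first map is given by the Fox derivatives of the relators, is exact. This is clear for $n=0$.

Suppose that it holds for $n-1$, and that a relator is imposed at stage $n$. Let $I_n$ be the kernel of $L_{n-1}\to L_n$. Tensoring the resolution for $L_{n-1}$ with $U_n$ gives a complex with homology $H_*(I_n,K)$. By Proposition~\ref{step}(3), this homology vanishes in dimension $2$. In dimension $1$ it is the free module on the class of the Fox derivative of the new relator. Adding a free summand for that relator makes the complex exact, which proves the claim.

Passing to the direct limit gives a free resolution
\begin{equation}\label{resolution}
0\to U(L)^{(R)}\to U(L)^{(X)}\to U(L)\to K\to0,\qquad R=\bigcup_nR_n.
\end{equation}
So $L$ has cohomological dimension at most $2$, and Theorem~\ref{thm.rips} is proved.

In the case $Q=0$ and $|X|=2$, the set $R$ is infinite, because the pair $x_0,y_0$ occurs in infinitely many triples. Then \eqref{resolution} embeds a free module of infinite rank into one of rank $2$. So $U(L)$ is not an Ore domain, although $L$ has no non-abelian free subalgebra.

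\section{Applications}\label{sec.applications}
\begin{proof}[Proof of Corollary~\ref{coro.chains}]
(1) We define an increasing chain $(L_\alpha)_{\alpha<\omega_1}$ of Lie algebras of countable dimension. Let $L_0$ be a Tarski monster. Obtain $L_{\alpha+1}$ by applying Theorem~\ref{thm.embedding} to $L_\alpha$ and a one-dimensional algebra, and take unions at limit ordinals. The union $L$ of the chain has dimension $\aleph_1$.

Let $x,y\in L$ be linearly independent, and let $\beta$ be least with $x,y\in L_\beta$. Then $\beta$ is zero or a successor, and in both cases $x$ and $y$ generate $L_\beta$. So a subalgebra of dimension at least $2$ is a union of some of the $L_\beta$, and hence is $L$ or one of the $L_\alpha$. These subalgebras form a well-ordered chain, and the assertion follows.

(2) There are countably many isomorphism classes of nonzero finite-dimensional Lie algebras over $K$. Apply Theorem~\ref{thm.embedding} to a family of representatives. The proper subalgebras of $L$ are finite-dimensional. The members of dimension at least $2$ in a chain of proper subalgebras all lie in the same $B_i$, so every chain is finite.
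\end{proof}

We end by showing that Theorem~\ref{thm.embedding} holds for all families exactly when the ground field is countable.

\begin{prop}\label{sharp}
Let $K$ be uncountable, and suppose that $B_1$ contains a non-abelian free subalgebra. Then no simple Lie algebra $L$ satisfies conditions \textup{(1)} and \textup{(2)} of Theorem~\ref{thm.embedding}.
\end{prop}
\begin{proof}
Suppose that $L$ exists. Let $x,y\in B_1$ freely generate a free subalgebra, and let $0\ne z\in B_2$. For each $n$, the Hall monomials of length at most $n$ in $x+\lambda z$ and $y$ are linearly independent when $\lambda=0$. So they are linearly independent for all but finitely many $\lambda\in K$.

As $K$ is uncountable, there is $\lambda\ne0$ such that $x+\lambda z$ and $y$ freely generate a free subalgebra. This subalgebra lies in no $B_i$, so it equals $L$. But a non-abelian free Lie algebra is not simple.
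\end{proof}

\end{document}
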